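\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\qed}{\hspace*{\fill}\rule{3mm}{3mm}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\N}{\mathcal N}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{Distance Estimates for the Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper contains a distance estimate and two convergence results for the Ricci flow
\begin{equation}
\frac{\partial g}{\partial t}=-2Ric
\end{equation}
on a closed manifold of dimension $n$, up to a finite singular time $T$. Ye [Ye] proved that $g(t)$ converges smoothly as $t\to T$ if $|Rm|$ lies in space-time $L^{\frac{n+2}{2}}$. At a genuine singularity one can still hope that the underlying metric spaces converge. The first obstacle is that the diameter is not known to stay bounded. This question goes back to [P] and is known as Perelman's bounded diameter conjecture. We prove the diameter bound, together with Gromov--Hausdorff convergence, in every dimension, provided that the scalar curvature blows up at most at the Type I rate. Nothing is assumed about the Ricci or Riemann curvature, or about the singularity models.

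We first fix some terminology. A solution on $M\times[0,T)$ has {\it Type I scalar curvature} if, for some constant $A$,
\begin{equation}\label{typeI}
R\le \frac{A}{T-t}\qquad\text{on }M\times[0,T).
\end{equation}
This holds for every Type I solution, that is, whenever $(T-t)|Rm|$ is bounded. It also holds for every solution of bounded scalar curvature. The latter extend smoothly in dimension four [O2], but can be singular in high dimensions [O1].

\head{Notations} Manifolds are closed and connected, and $n\ge2$. We write $d_t$, $\diam_t$, $B_t(x,r)$ and $V_t(x,r)$ for the distance, the diameter, the closed ball and its volume with respect to $g(t)$. The volume element is $dq$, and $\mu(g,\tau)$ is Perelman's entropy.

\medskip
The first theorem is the estimate, the second is a global convergence result, and the third describes the limit locally.

\head{Theorem A-1} {\it For each $n$ and all positive $A,Y$ there is a constant $C=C(n,A,Y)$ with the following property. Let $g(t)$ be a smooth solution of the Ricci flow on $M\times[0,T)$, $T<\infty$. Assume (\ref{typeI}), and assume $\mu(g(0),\tau)\ge-Y$ for $0<\tau\le3T$. Then for all $x,y\in M$ and $T/2\le s<t<T$ we have
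\begin{equation}\label{shrink}
d_s(x,y)\le d_t(x,y)+C\sqrt{t-s}
\end{equation}
and
\begin{equation}\label{expand}
d_t(x,y)\le C\left(d_s(x,y)+\sqrt{t-s}\right).
\end{equation}}

Such a $Y$ exists for every initial metric, so (\ref{typeI}) is the only real hypothesis.

\head{Remark 1} The new estimate is (\ref{expand}). The estimate (\ref{shrink}) is an easy consequence of known heat kernel bounds. Bamler and Zhang [BZ1, BZ2] proved (\ref{expand}) when $T-t$ is comparable to $T-s$. Iterating their estimate loses a constant factor on each dyadic time interval, and so bounds the diameter only by a negative power of $T-t$.

\head{Theorem A-2} {\it Let $g(t)$ be a smooth solution on $M\times[0,T)$, $T<\infty$, with Type I scalar curvature. Then
$$\sup_{0\le t<T}\diam_t M<\infty.$$
Moreover, $d_t$ converges uniformly as $t\to T$ to a continuous pseudometric $d_T$. The quotient $M_T=M/\{d_T=0\}$ is a compact geodesic space, and $(M,g(t))$ converges to $M_T$ in the Gromov--Hausdorff sense.}

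\head{Remark 2} The diameter bound was known in several cases. Topping [T] proved it when $\int R_+^{(n-1)/2}dq$ stays bounded; for $n\ge4$ this condition already fails on $S^2\times T^{n-2}$. Bounded scalar curvature is covered by [BZ1, BZ2], and the K\"ahler case is studied in [GPSS]. In dimension three, Gianniotis [G2] treated Type I solutions and Fang and Li [FL] treated all solutions. Li [L] proved Gromov--Hausdorff convergence in dimension three and under positive isotropic curvature. As far as we know, Theorem A-2 is new in every dimension $n\ge4$, even for Type I solutions.

\head{Theorem A-3} {\it Under the hypotheses of Theorem A-1 there is $C=C(n,A,Y)$ such that, for $x\in M$ and $0<r\le\sqrt{T/2}$,
\begin{equation}\label{balls}
B_{T-r^2}(x,r)\subset B_T(x,Cr),\qquad B_T(x,r)\subset B_{T-r^2}(x,Cr).
\end{equation}
The least number $N(r)$ of balls of radius $r$ that cover $M_T$ satisfies
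\begin{equation}\label{cover}
C^{-1}\,\mathrm{Vol}(M,g(T-r^2))\le r^nN(r)\le C\,\mathrm{Vol}(M,g(T-r^2)).
\end{equation}}

Thus the rate at which volume is lost determines the upper and lower box dimensions of $M_T$.

\head{Remark 3} Theorem A-2 is also a statement about blow-up: an unbounded diameter forces $(T-t)\max R$ to be unbounded. We do not prove the diameter bound without (\ref{typeI}).

\medskip
The proof of (\ref{expand}) is an induction on entropy. We consider balls that expand enormously and whose entropy is as large as this allows. Inequalities for the relative entropy of heat kernels show that one can travel around the points of least entropy, unless all points have the same entropy. In that case the flow resembles the product of a compact space with $\R^k$. A hole-filling inequality then shows that the $\R^k$-coordinates do not degenerate at most points. No structure theory of singular limits is needed.

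Several ideas come from earlier work. Induction on a monotone quantity, and the control of splitting maps by its summable pinching, are due to Naber and Valtorta [NV] and to Cheeger, Jiang and Naber [CJN]. They were adapted to the Ricci flow in [G1, G2, FL]. Replacing a soliton potential by a solution of the heat equation, as in Lemma 2.2, is an idea found in [HJ, FL]. Heat kernel bounds under (\ref{typeI}) were used by Hallgren [H].

\section{Distance Estimates}

\subsection{Heat kernels}

Fix $n,A,Y$. Unless indicated otherwise, constants $C$ depend only on them. A smooth Ricci flow on $M\times[-2T,0]$ is {\it admissible of range $T$} if $R\le A/|t|$ for $t<0$, and $\mu(g(t),\tau)\ge-Y$ for all $t$ and all $0<\tau\le4T$. We work at times $t\ge-T$, where $R\ge-n/2T$. Admissibility is preserved by parabolic rescaling.

In Theorem A-1, shift $t$ to the time origin. By the monotonicity of $\mu$, the result is an admissible flow of range $t-s$. So it suffices to compare $d_{-T}$ and $d_0$ on admissible flows.

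Let $K(x,t;y,s)$ be the heat kernel and put $\nu_{x,t;s}=K(x,t;\cdot,s)\,dq$. This is a probability measure. A function $w$ is {\it caloric} if $\Box w=(\partial_t-\Delta)w=0$. In that case $\Box|\nabla w|^2=-2|\nabla^2w|^2$. With $\nu=\nu_{x,t;s}$ and $\tau=t-s$ it follows that
\begin{equation}\label{bochner}
\frac{d}{ds}\int|\nabla w|^2d\nu=-2\int|\nabla^2w|^2d\nu,
\end{equation}
\begin{equation}\label{grad}
|\nabla w|^2(x,t)\le\min\Big\{\int|\nabla w|^2d\nu,\ \frac1{2\tau}\int w^2d\nu\Big\}.
\end{equation}

We use three known inequalities, valid on every closed Ricci flow. The first is the Poincar\'e inequality [HN], [B, Theorem 11.1]:
\begin{equation}\label{poinc}
\Big\|w-\int w\,d\nu\Big\|_{L^p(\nu)}\le C\sqrt\tau\,\|\nabla w\|_{L^p(\nu)},\qquad p=1,2 .
\end{equation}
The second follows from the logarithmic Sobolev inequality of [HN] by Herbst's argument. For a $1$-Lipschitz function $w$ and a probability measure $\nu'$,
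\begin{equation}\label{T1}
\Big|\int w\,d\nu'-\int w\,d\nu\Big|^2\le4\tau H(\nu'|\nu),\qquad H(\nu'|\nu)=\int\log\frac{d\nu'}{d\nu}\,d\nu'.
\end{equation}
The third is the dual form of Wang's Harnack inequality [W, KS]. For $p>1$,
\begin{equation}\label{wang}
\int K(y,t;\cdot,s)^pK(x,t;\cdot,s)^{1-p}dq\le\exp\frac{p(p-1)d_t(x,y)^2}{4\tau}.
\end{equation}

For base points at time $0$ we write $\nu_x(\tau)=\nu_{x,0;-\tau}=K_x\,dq$, with $K_x=(4\pi\tau)^{-n/2}e^{-f_x}$. Put
$$\N_x(\tau)=\int f_x\,d\nu_x(\tau)-\frac n2,\qquad \W_x=(\tau\N_x)',\qquad S_x=Ric+\nabla^2f_x-\frac g{2\tau}.$$
The functions $\N_x$ and $\W_x$ are nonincreasing with values in $[-Y,0]$, and $\W_x'=-2\tau\int|S_x|^2d\nu_x$; see [P, HN].

\head{Lemma 2.1} {\it On an admissible flow, let $-T\le s<t\le0$ and $\tau=t-s$.

(a) $C^{-1}\tau^{-n/2}e^{-Cd_s(x,y)^2/\tau}\le K(x,t;y,s)\le C\tau^{-n/2}e^{-d_s(x,y)^2/C\tau}$.

(b) There is $C_0=C_0(n,A,Y)$ such that $|w(x,t)-w(x,s)|\le\frac12C_0\sqrt\tau$ for every caloric $w$ with $|\nabla w|\le1$ at time $s$. Moreover, $d_s\le d_t+C_0\sqrt\tau$.

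(c) If $t\le s/4$, then $d_t\le C(d_s+\sqrt\tau)$.

(d) $C^{-1}r^n\le V_s(x,r)\le Cr^n$ for $r\le\sqrt{|s|}$, and $V_s(x,L\sqrt\tau)\le Ce^{CL}\tau^{n/2}$.

(e) If $t<0$, $s\le2t$ and $d_t(x,z)\le L\sqrt{|t|}$, then $\nu_{z,t;s}\le C(L)\,\nu_{x,0;s}$.

(f) If $\tau\ge2$, then $|\N_x(\tau)-\N_y(\tau)|\le C(d_{-1}(x,y)+1)/\sqrt\tau$.}

\head{Proof} The first part of (d) is Perelman's noncollapsing theorem together with the noninflating theorem [Z], [B, Theorem 8.1]. The second part follows by covering.

By [B, Theorem 7.2], the upper bound in (a) holds with $d_s(z,y)$ in place of $d_s(x,y)$, for some point $z$ independent of $y$. The constant curve at $x$ has reduced length at most $A$. Hence $K(x,t;x,s)\ge e^{-A}(4\pi\tau)^{-n/2}$ by [P, Corollary 9.5]. Thus $d_s(x,z)\le C\sqrt\tau$, which gives the upper bound in (a). This and (d) give the first part of (b). For the second part, take $w(\cdot,s)=d_s(x,\cdot)$ and use (\ref{grad}).

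Bamler and Zhang [BZ1, Theorems 1.1 and 1.4] prove the lower bound in (a) and the inequality in (c) when $\tau R$ is bounded above on $M\times[s-\tau,t]$. The constants depend on that bound, $n$ and $Y$. This gives (c). It also gives the lower bound in (a) between the times $s$ and $s'=(s+t)/2$. The measure $\nu_{x,t;s'}$ gives mass at least $\frac12$ to $B_{s'}(x,C\sqrt\tau)$. So the full lower bound follows from the semigroup property and (b).

By (a) and (b), the inequality in (e) holds at time $(1+c)t$ for a small constant $c>0$. It persists to earlier times by the maximum principle.

Finally, let $\N^*(x,t)$ be the Nash entropy based at $(x,t)$ and evaluated at time $-\tau$. By [B, Theorem 5.9], $|\nabla\N^*|^2+|\Box\N^*|\le C/\tau$ on $M\times[-1,0]$. Together with (b) this gives (f). \qed

\medskip
Part (b) proves the estimate (\ref{shrink}). The rest of this section proves (\ref{expand}).

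Assume $T\ge64$. Let $h_x$ be the caloric function on $[-64,0]$ for which
$$v_x=h_x-4\tau\big(f_x-\tfrac n2-\N_x(\tau)\big),\qquad \tau=-t,$$
vanishes at $\tau=64$. By Lemma 2.1 and (\ref{grad}), $h_x$ is bounded by $C(1+d_t(x,\cdot)^2)$, and so is $|\nabla h_x|$ for $t\ge-32$.

\head{Lemma 2.2} {\it Let $0<\sigma\le64$. Then
$$\int(v_x^2+|\nabla v_x|^2)\,d\nu_x(\sigma)+\int_\sigma^{64}\!\!\int|\nabla^2h_x+4\tau Ric-2g|^2d\nu_x\,d\tau\le C\big(\W_x(\sigma)-\W_x(64)\big).$$}

\head{Proof} Drop the index $x$ and put $P=\tau(2\Delta f-|\nabla f|^2+R)+f-n$. Then $\Box(\tau f)=-P-n/2$. The Bianchi identity gives $\nabla P=2\tau e^f\operatorname{div}(e^{-f}S)$. Hence
\begin{align*}
\frac d{dt}\int|\nabla v|^2d\nu&=-2\int|\nabla^2v|^2d\nu-16\tau\int\langle\nabla^2v,S\rangle d\nu\\
&\le-\int|\nabla^2v|^2d\nu+64\tau^2\int|S|^2d\nu.
\end{align*}
Integrate in time, and note that $\nabla^2h+4\tau Ric-2g=\nabla^2v+4\tau S$. Since $\int v\,d\nu=0$, the bound for $v$ itself follows from (\ref{poinc}). \qed

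\subsection{Vertices}

Fix a nonprincipal ultrafilter on the integers. Limits in $i$ are taken along it, and ``almost all $i$'' refers to it.

Consider a sequence of admissible flows $(M_i,g_i)$ with ranges $T_i\to\infty$ and base points $o_i$. A {\it bounded set} is a sequence of subsets of $B_{-1}(o_i,L)$, for some fixed $L$. Let $X$ be the set of bounded sequences $x=(x_i)$. For $x,y\in X$ we write $\N_x(\tau)$, $d_t(x,y)$ and $w(x)$ for the limits of $\N_{x_i}(\tau)$, $d_t(x_i,y_i)$ and $w_i(x_i,0)$.

The following consequence of Lemma 2.1 (a), (d) will often be used without comment. Suppose that functions at a time $s$ grow at most at a fixed exponential rate, and tend to zero in measure on bounded sets. Then their integrals against $\nu_{x_i,t_i;s}$ tend to zero, provided that $x\in X$ and $t_i-s$ is bounded below.

By Lemma 2.1 (b), the limit
$$D(x,y)=\lim_{t\uparrow0}d_t(x,y)\in[0,\infty]$$
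exists, and $d_t\le D+C_0\sqrt{|t|}$. If $D(x,y)<\infty$, then $x$ and $y$ are joined by a minimizing $D$-geodesic in $X$. To see this, take minimizing $g_i(t_i)$-geodesics, with $t_i\to0$ so slowly that their lengths tend to $D(x,y)$.

We call $x\in X$ a {\it vertex} if $\N_x(\tau)$ does not depend on $\tau$. In that case $\W_{x_i}(\tau)$ tends to the same constant, because $\tau\N_{x_i}(\tau)$ is concave. Put
$$J_\tau(z,x)^2=\lim_i4\tau H\big(\nu_{z_i}(\tau)\,|\,\nu_{x_i}(\tau)\big).$$

\head{Lemma 2.3} {\it If $D(x,y)<\infty$, then for every $z\in X$
\begin{equation}\label{triangle}
J_\tau(z,x)\le J_\tau(z,y)+D(x,y).
\end{equation}
If $x$ is a vertex, then for every $z\in X$ and $0<\tau\le64$
\begin{equation}\label{vertex}
h_x(z)=D(x,z)^2=J_\tau(z,x)^2+4\tau\big(\N_z(\tau)-\N_x\big)<\infty.
\end{equation}}

\head{Proof} The function $(a,b)\mapsto a^pb^{1-p}$ is convex. So the semigroup property and (\ref{wang}) give, at time $-\tau$ and for $\sigma<\tau$,
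$$\int K_y^pK_x^{1-p}dq\le\iint\exp\frac{p(p-1)d_{-\sigma}^2}{4(\tau-\sigma)}\,d\nu_x(\sigma)\,d\nu_y(\sigma).$$
Let $i\to\infty$ and then $\sigma\to0$. By Lemma 2.1 (a), the right side tends to $\exp(p(p-1)D(x,y)^2/4\tau)$. By Jensen's inequality, the logarithm of the left side is at least $(p-1)H(\nu_z|\nu_x)-pH(\nu_z|\nu_y)$. Therefore
$$J_\tau(z,x)^2\le\frac p{p-1}J_\tau(z,y)^2+p\,D(x,y)^2.$$
Minimizing over $p$ gives (\ref{triangle}).

Let $x$ be a vertex. By Lemma 2.2, $v_x\to0$ in measure on bounded sets. It has quadratic growth, so $\int v_x\,d\nu_z(\tau)\to0$. Integrating the definition of $v_x$ against $\nu_z(\tau)$ now gives
$$h_x(z)=J_\tau(z,x)^2+4\tau(\N_z(\tau)-\N_x).$$
In particular $J_\tau(z,x)^2\to h_x(z)$ as $\tau\to0$. By (\ref{T1}) with $w=d_{-\tau}(x,\cdot)$, we have $d_{-\tau}(x,z)\le J_\tau(z,x)+C_0\sqrt\tau$. Hence $D(x,z)^2\le h_x(z)<\infty$. The reverse inequality follows from (\ref{triangle}) with $y=z$. \qed

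\head{Lemma 2.4} {\it Let $x,y$ be vertices with $\N_x=\N_y=W$ and $D(x,y)>0$. Suppose that $\N_z\ge W$ and $D(z,x)=D(z,y)+D(y,x)$. Then $\N_z\equiv W$.}

\head{Proof} Let $\tau\le64$ and $e=4\tau(\N_z(\tau)-W)\ge0$. By Lemma 2.3,
$$D(z,x)-\sqrt{D(z,x)^2-e}\ \ge\ D(z,y)-\sqrt{D(z,y)^2-e}.$$
If $e>0$, the function $r-\sqrt{r^2-e}$ is strictly decreasing, and this is impossible. So $\N_z(\tau)=W$ for $\tau\le64$. By monotonicity the same holds for all $\tau$. \qed

\subsection{Critical sequences}

We measure the expansion of distances by the scale invariant quantity
$$\omega(x,r)=r^{-1}\sup\{d_0(x,y):d_{-r^2}(x,y)\le(C_0+1)r\}.$$
Subdividing a geodesic and using Lemma 2.1 (b), (c), we get
\begin{equation}\label{subdiv}
\omega(x,r)\le C\sup\{\omega(y,r/2):d_{-r^2}(x,y)\le Cr\}.
\end{equation}
We also need the pseudometric $\delta(x,y)=\sup|w(x,0)-w(y,0)|$. Here $w$ ranges over the caloric functions on $[-1,0]$ with $|\nabla w|\le1$. By Lemma 2.1 (b),
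\begin{equation}\label{delta}
d_{-1}-C_0\le\delta\le d_{-r^2}+C_0r\qquad(0<r\le1).
\end{equation}

Call a real number $w$ {\it good} if there is an $L$ such that, on every admissible flow,
$$Lr^2\le T\ \text{ and }\ \N_x(Lr^2)\ge w\quad\Longrightarrow\quad\omega(x,r)\le L.$$
Positive numbers are good, and any number larger than a good one is good.

Suppose that $-Y$ is good. Then $\omega(x,\sqrt{T/L})\le L$ for all $x$. Subdividing geodesics and applying Lemma 2.1 (c) a bounded number of times, we obtain $d_0\le C(d_{-T}+\sqrt T)$. This is (\ref{expand}).

So {\it we assume from now on that $-Y$ is not good}, and we seek a contradiction. Let $W\in[-Y,0]$ be the infimum of the good numbers. A sequence of pointed flows as in \S2.2, together with numbers $\Lambda_i\to\infty$, is {\it critical} if it has the following three properties.

\medskip
(C1) $\N_x(\tau)\ge W$ for all $x\in X$ and $\tau>0$.

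(C2) On each bounded set, $\omega(\cdot,r)\le\Lambda_i$ for all $r\le\frac12$, for almost all $i$.

(C3) The function $\phi=\lim\phi_i$ is not constant on $X$, where $\phi_i=d_0(o_i,\cdot)/\Lambda_i$.

\medskip
By (C2), $|\phi(x)-\phi(y)|\le d_t(x,y)+\sqrt{|t|}$ for $-\frac14\le t<0$. So $\phi$ is finite, and $1$-Lipschitz with respect to $D$.

\head{Lemma 2.5} {\it A critical sequence exists.}

\head{Proof} The number $W-1/i$ is not good. So there are flows, points $x_i$ and numbers $L_i\to\infty$ with $T_i\ge L_i$, $\N_{x_i}(L_i)\ge W-1/i$ and $\omega(x_i,1)\to\infty$. Put $\rho_i=L_i^{1/4}$ and
$$\mathcal T_i=\{(y,r):r>0,\ \delta(x_i,y)+\rho_ir\le\rho_i\},\qquad\Lambda_i=\sup_{\mathcal T_i}\omega.$$
The supremum is finite because each flow is smooth up to time $0$. It tends to infinity because $(x_i,1)\in\mathcal T_i$.

Choose $(o_i,r_i)\in\mathcal T_i$ with $\omega(o_i,r_i)\ge\Lambda_i/2$. By (\ref{delta}), $\mathcal T_i$ contains every $(y,r)$ with $r\le r_i/2$ and $d_{-r_i^2}(o_i,y)\le(\rho_i/2-C_0)r_i$. All these $y$ satisfy $\N_y(L_i)\ge W-o(1)$, by (\ref{delta}) and Lemma 2.1 (f). Now rescale so that $r_i=1$. \qed

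\medskip
Call a sequence {\it cylindrical} if all points of $X$ are vertices with the same entropy.

\head{Proposition 2.6} {\it Every critical sequence is cylindrical, with $\N\equiv W$.}

\head{Proof} Let $\mathcal V=\{x\in X:\N_x\equiv W\}$. We first show that $\mathcal V$ is not empty. By (C3) there is a bounded sequence $y_i^1$ with $\omega(y_i^1,\frac12)\to\infty$. By (\ref{subdiv}) and (\ref{delta}) we find points $y_i^j$ with
$$\omega(y_i^j,2^{-j})\ge C^{-j}\omega(y^1_i,\tfrac12),\qquad\delta(y_i^j,y_i^{j+1})\le C2^{-j}.$$
They all lie in one bounded set. Let $j_i\to\infty$ so slowly that $\omega(y_i^{j_i},2^{-j_i})\to\infty$, and put $y=(y_i^{j_i})$. Since $W+\epsilon$ is good for every $\epsilon>0$, we have $\N_y(\tau)\le W$ for every $\tau$. So $y\in\mathcal V$ by (C1). In particular $D$ is finite, by Lemma 2.3.

Next let $y\notin\mathcal V$. Then $\N_y(\tau)>W+\epsilon$ for some $\tau,\epsilon>0$. Since $W+\epsilon$ is good, $\omega(y_i,r)$ is bounded for some fixed $r>0$. If $D(y,y')<r$, then $d_{-r^2}(y,y')<(C_0+1)r$, and therefore $\phi(y')=\phi(y)$. So $\phi$ is constant near each point of $X\setminus\mathcal V$.

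Suppose that there is a point $z\notin\mathcal V$. Let $x\in\mathcal V$, and join $z$ to $x$ by a minimizing geodesic. By Lemma 2.4 it does not meet $\mathcal V$ before its end point. Hence $\phi(z)=\phi(x)$. This holds for all $z\notin\mathcal V$ and all $x\in\mathcal V$, so $\phi$ is constant. This contradicts (C3). \qed

\subsection{Coordinates}

Let $16\le\tau_1\le32$ and $0<\sigma\le1$. A sequence $w=(w_i)$ of caloric functions is {\it linear on} $[-\tau_1,-\sigma]$ if $|w_i|+|\nabla w_i|$ has uniform quadratic growth and
$$\int_{-\tau_1}^{-\sigma}\!\int|\nabla^2w_i|^2\,d\nu_{o_i,-\sigma/2;t}\,dt\to0 .$$
Such sequences form a vector space. For each of them there is a number $q(w)\ge0$ such that, on bounded sets and uniformly in $t$,
\begin{equation}\label{linear}
\begin{array}{ll}
|\nabla w_i|^2\le q(w)+o(1)&\text{for }-\tau_1/2\le t\le0,\\[2pt]
|\nabla w_i|^2\to q(w)\text{ in }L^1&\text{for }-\tau_1/2\le t\le-\sigma.
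\end{array}
\end{equation}
Indeed, by (\ref{bochner}) the integral $\int|\nabla w_i|^2d\nu_{o_i,-\sigma/2;t}$ tends to a constant $q(w)$, uniformly on $[-\tau_1,-\sigma]$. Choose times in $[-\tau_1,-\frac34\tau_1]$ at which the integral of $|\nabla^2w_i|^2$ tends to zero. At these times $|\nabla w_i|^2\to q(w)$ in measure, by (\ref{poinc}). The first line of (\ref{linear}) now follows from (\ref{grad}). The second follows from the first and the convergence of the integrals.

Clearly $q$ is a quadratic form, and $w$ is constant on $X$ if $q(w)=0$. We write $w\sim w'$ if $q(w-w')=0$.

In a cylindrical sequence, put $\ell_{xy}=h_x-h_y$ for $x,y\in X$. By Lemma 2.2 and Lemma 2.1 (e), $\ell_{xy}$ is linear on $[-32,-\sigma]$ for every $\sigma$.

\head{Lemma 2.7} {\it In a cylindrical sequence, let $u^1,\dots,u^k$ be $q$-orthonormal and linear on $[-16,-1]$, with $|\nabla u^a|\le2$. Assume that for all $x,y$ we have $\ell_{xy}\sim c\cdot u$ for some $c\in\R^k$. Then $u:X\to\R^k$ is onto, and
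$$|u(x)-u(y)|=D(x,y),\qquad\ell_{xy}\sim2(u(y)-u(x))\cdot u .$$}

\head{Proof} By (\ref{linear}) and Lemma 2.1 (b), $|u(x)-u(y)|\le D(x,y)$.

On each flow we have $\frac d{d\tau}H(\nu_y|\nu_x)=-\int|\nabla(f_x-f_y)|^2d\nu_y$. By (\ref{vertex}), $H(\nu_y|\nu_x)\to D(x,y)^2/4\tau$. By Lemma 2.2, $\nabla\ell_{xy}-4\tau\nabla(f_x-f_y)\to0$ in $L^2$ on bounded sets. Integrating over $1\le\tau\le2$ we obtain $|c|^2/32\le D(x,y)^2/8$, that is, $|c|\le2D(x,y)$. On the other hand, (\ref{vertex}) gives
$$2D(x,y)^2=\ell_{xy}(y)-\ell_{xy}(x)=c\cdot(u(y)-u(x)).$$
So equality holds in both bounds, and $c=2(u(y)-u(x))$.

Since $X$ is geodesic, $u(X)$ is convex. It remains to show that $u(X)$ lies in no half-space. Suppose that $w=\xi\cdot u\le b$ on $X$, with $|\xi|=1$. Put $I(\tau)=\int e^{\gamma w}d\nu_o(\tau)$ for $\gamma>0$. By (\ref{linear}),
$$I'=\gamma^2\int|\nabla w|^2e^{\gamma w}d\nu_o=\gamma^2I+o(1)\qquad\text{on }[1,4].$$
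Also $I(1)\ge e^{\gamma w(o)}$ by Jensen's inequality. Hence $\lim I(4)\ge e^{3\gamma^2+\gamma w(o)}$. But $\lim I(4)\le e^{\gamma(b+C)}$ by Lemma 2.1 (b). This is impossible for large $\gamma$. \qed

\medskip
The next proposition passes from one scale to the following one. Its last part is the hole-filling inequality, and there it is essential that $C_*$ and $\eta$ do not depend on $m$. We put
$$\lambda=100n(C_0+1),\qquad\beta=\frac1{100n},$$
and we abbreviate $u(x,0)$ to $u(x)$.

\head{Proposition 2.8} {\it There are positive constants $\eta$, $C_*$ and $C_m$ $(m\ge1)$ with the following property. Consider an admissible flow of range at least $1/\eta$, a point $y$, and a set $\Omega\supset B_{-1}(y,1/\eta)$. Let $u=(u^1,\dots,u^k)$, $1\le k\le n$, be caloric on $[-16,0]$ with $|\nabla u^a|\le2$. Put $E=\{x\in\Omega:|u(x)-u(y)|\le\lambda\}$. Assume:

\smallskip
(H1) $|\N_x(\tau)-\N_y(1)|\le\eta$ for $x\in B_{-1}(y,1/\eta)$ and $\eta\le\tau\le1/\eta$.

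(H2) For some $x\in E$ and all $a,b$,
$$\int_1^{16}\!\!\int|\nabla^2u|^2d\nu_x\,d\tau\le\eta,\qquad\Big|\int\langle\nabla u^a,\nabla u^b\rangle d\nu_x(1)-\delta_{ab}\Big|\le\eta.$$

(H3) $\diam_{-1}E\le3\lambda$.

\smallskip\noindent Then the following hold.

\smallskip
(i) Every point within distance $\lambda/2$ of $u(y)$ is at distance less than $\beta$ from $u(E)$.

(ii) $d_{-1/4}(x,x')\le|u(x)-u(x')|+C_0$ for $x,x'\in E$.

(iii) Let $x_0,\dots,x_k\in E$ satisfy $|u(x_a)-u(x_0)-\frac14e_a|\le4\beta$ for $1\le a\le k$, where $e_a$ is the standard basis. Put $G=\sum_{a=0}^k(\W_{x_a}(4^{-m})-\W_{x_a}(64))$. Then for every $z\in E$, with $t'=-4^{-m-1}$,
\begin{equation}\label{hole}
\int_{-1}^{-4^{-m}}\!\!\int|\nabla^2u|^2d\nu_{z,t';t}\,dt\le C_*\int_{-4}^{-1}\!\int|\nabla^2u|^2d\nu_{z,t';t}\,dt+C_mG .
\end{equation}}

\head{Proof} {\it Step 1.} Let $\nu=\nu_{z,t';t}$, with $z\in E$, $t'\in[-\frac12,0]$ and $t\in[-4,-1]$. Norms in this step are those of $L^2(\nu)$. We claim that there is $\eta_0=\eta_0(n,A,Y)>0$ such that, if $\|\nabla^2u\|^2\le\eta_0$, then every smooth $w$ satisfies
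\begin{equation}\label{VP}
\|\nabla w\|\le Cb,\qquad\text{where }\ b=\|\nabla^2w\|+\sum_a\Big|\int\langle\nabla w,\nabla u^a\rangle d\nu\Big|.
\end{equation}
We may assume that $\|\nabla w\|=1$, $\int w\,d\nu=0$ and $b\le1$. Put $w_a=\langle\nabla w,\nabla u^a\rangle$. By (\ref{poinc}),
$$\|w\|\le C,\qquad\big\||\nabla w|-1\big\|\le Cb,\qquad\int|w_a|\,d\nu\le C(b+\sqrt{\eta_0}).$$
Since $|w_a|\le2|\nabla w|$, it follows that $\|w_a\|^2\le C(b+\sqrt{\eta_0})$.

Let $\chi\ge0$ be a cutoff function on $\R^k$, equal to $1$ within distance $\lambda/4$ of $u(y)$ and to $0$ beyond distance $\lambda/2$. Let $\psi=\chi(u(\cdot,t))$ on $\Omega$ and $\psi=0$ elsewhere. By Lemma 2.1 (b), $\psi$ is supported in $E$ and equals $1$ on $B_t(y,1)$. By (H3), $E$ lies well inside $\Omega$, so $\psi$ is smooth. By (H3) and Lemma 2.1 (a), $\nu$ is comparable to $dq$ on $E$. Therefore
\begin{align*}
C^{-1}-Cb\le\int\psi|\nabla w|^2dq&=-\int\psi\,w\,\Delta w\,dq-\sum_a\int_E(\partial_a\chi)\,w\,w_a\,dq\\
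&\le Cb+C(b+\sqrt{\eta_0})^{1/2}.
\end{align*}
For small $\eta_0$ this bounds $b$ from below, which proves (\ref{VP}).

\smallskip
{\it Step 2.} For $x_0,\dots,x_k$ as in (iii), put $\ell_a=h_{x_0}-h_{x_a}$. We show that, if $\eta$ is small, then (i) and (ii) hold and the matrix
$$B_{ab}=\int\langle\nabla\ell_a,\nabla u^b\rangle d\nu$$
satisfies $\|B^{-1}\|\le4$ for every $\nu$ as in Step 1.

Otherwise take counterexamples with $\eta\to0$, based at $y$ and normalized by $u(y)=0$. By (H1) the sequence is cylindrical. By (H2) and Lemma 2.1 (e), the $u^a$ are linear on $[-16,-1]$ and $q$-orthonormal.

For $x,x'\in X$, let $w=\ell_{xx'}-c\cdot u$ be $q$-orthogonal to all $u^a$. Apply (\ref{VP}) with $\nu=\nu_{y,-1/2;t}$, at times $t$ at which the $L^2(\nu)$-norms of $\nabla^2w$ and $\nabla^2u$ tend to zero. This gives $q(w)=0$. So Lemma 2.7 applies. It yields (i) and (ii) for almost all $i$. Together with (\ref{linear}), it also shows that $B_{ab}\to2(u^b(x_a)-u^b(x_0))$. This limit is within $\frac18$ of $\frac12I$ in operator norm. We have reached a contradiction.

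\smallskip
{\it Step 3.} Now let $t'=-4^{-m-1}$. By Lemma 2.2 and Lemma 2.1 (c), (e),
\begin{equation}\label{hessl}
\sum_a\int_{-4}^{-4^{-m}}\!\!\int|\nabla^2\ell_a|^2d\nu_{z,t';t}\,dt\le C(m)G.
\end{equation}
Let $F$ be the sum of $C(m)G$ and the double integral on the right of (\ref{hole}). It suffices to bound the left side of (\ref{hole}) by $CF$. That side is at most $2k$ by (\ref{bochner}), so we may assume $F\le\eta_0$.

Choose $t\in[-4,-1]$ at which $\|\nabla^2u\|^2+\sum_a\|\nabla^2\ell_a\|^2\le F$. By Step 2, for each $b$ there is $c\in\R^k$ with $|c|\le C$ such that the gradient of $w=u^b-\sum c_a\ell_a$ is orthogonal in $L^2(\nu)$ to every $\nabla u^a$. By (\ref{VP}), $\|\nabla w\|^2\le CF$. The function $w$ is caloric. So by (\ref{bochner}) the integral of $|\nabla^2w|^2$ over all later times is at most $CF$. Together with (\ref{hessl}) this proves (\ref{hole}). \qed

\subsection{Proof of the estimate (\ref{expand})}

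Take a critical sequence. It is cylindrical by Proposition 2.6. We shall contradict (C3) by showing that $\phi$ is constant. The index $i$ is mostly suppressed, and all assertions are made for almost all $i$.

\head{Step 1. Coordinates at unit scale.} Choose a $q$-orthonormal basis $v^1,\dots,v^k$ of the span of the $\ell_{xy}$, modulo $\sim$. By (\ref{linear}), $k\le n$. Also by (\ref{linear}), at time $-16$ each $v^a$ is $2$-Lipschitz on a ball about $o_i$ whose radius tends to infinity. Extend it from that ball to a $2$-Lipschitz function on $M_i$. Let $u^a$ be the caloric function with these initial values.

By (\ref{grad}), $\nabla(u^a-v^a)\to0$ uniformly on bounded sets at each later time. So $\langle\nabla u^a,\nabla u^b\rangle\to\delta_{ab}$ in measure on bounded sets, at each time in $[-16,0)$. Put
$$\E(x,s)=\int_{s^2}^{16}\!\int|\nabla^2u|^2d\nu_x\,d\tau .$$
By (\ref{bochner}), $\E\le2k$, and
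\begin{equation}\label{top}
\E(\cdot,s)\to0\quad\text{uniformly on bounded sets, for each fixed }s>0.
\end{equation}

Lemma 2.7 now identifies $X$, modulo $\{D=0\}$, with $\R^k$. We regard $\phi$ as a Lipschitz function on $\R^k$. By (C3), $k\ge1$ and $\phi$ is not constant on some unit cube $Q_0$.

Let $\Omega=B_{-1}(o_i,L_i)$, where $L_i\to\infty$ so slowly that
\begin{equation}\label{proper}
d_{-1}(x,x')\le|u(x)-u(x')|+C_0+1\qquad\text{for }x,x'\in\Omega .
\end{equation}

\head{Step 2. A tree of cubes.} Fix $\theta>0$. On the $i$-th flow we construct a tree of dyadic subcubes of $Q_0$. Cubes of generation $j$ have side $s_j=2^{-j}$. Each cube $Q$ of the tree, of side $s$, comes with a point $y_Q\in\Omega$ such that $u(y_Q)\in Q$ and the set
$$E(Q)=\{x\in\Omega:|u(x)-u(y_Q)|\le\lambda s\}$$
satisfies
\begin{equation}\label{ind}
\diam_{-s^2}E(Q)\le3\lambda s .
\end{equation}
For $Q_0$ this holds by (\ref{proper}). All the sets $E(Q)$ will lie in the bounded set $E(Q_0)$.

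Call $Q$ {\it light} if $\diam_0E(Q)\le\theta\Lambda_is$. Call it {\it degenerate} if it is not light and $\E(x,s)>\eta/4$ for all $x\in E(Q)$. Light and degenerate cubes are the leaves of the tree. The other cubes are called {\it inner}.

Let $Q_i$ be any sequence of inner cubes. Base the flows at $y_{Q_i}$ and rescale them so that $Q_i$ has side $1$. The result is again a critical sequence: (C1) and (C2) are inherited, and (C3) holds because $Q_i$ is not light. By Proposition 2.6 its entropy is identically $W$. Since the $Q_i$ were arbitrary, (H1) holds at every inner cube after rescaling.

Condition (H3) is (\ref{ind}). For (H2), take $x\in E(Q)$ with $\E(x,s)\le\eta/4$. By the polarized form of (\ref{bochner}),
$$\Big|\int\langle\nabla u^a,\nabla u^b\rangle d\nu_x(s^2)-\delta_{ab}\Big|\le2\E(x,s)+o(1)\le\eta .$$
So Proposition 2.8 applies to every inner cube $Q$.

We add all $2^k$ children $Q'$ of an inner cube $Q$ to the tree. Part (i) provides the points $y_{Q'}$. We have $E(Q')\subset E(Q)$, and part (ii) gives (\ref{ind}) for $Q'$.

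For fixed $i$ and very small $s$ we have $g(0)\le4g(-s^2)$. Then (\ref{ind}) shows that every cube of side $s$ is light. So the tree is finite, and its leaves partition $Q_0$.

\head{Step 3. The degenerate leaves have total volume $o(1)$.} By (\ref{top}), $Q_0$ is not degenerate, so we may assume that it is inner. For $a\in Q_0$, let $J(a)$ be the generation of the leaf containing $a$. By part (i), applied to the parent of this leaf, there is a measurable map $a\mapsto y(a)\in\Omega$ with finitely many values such that
$$|u(y(a))-a|\le\beta s_{J(a)-1}.$$
Then $y(a)\in E(Q)$ for every cube $Q$ of the tree that contains $a$. Let $F_j=\{a:J(a)>j\}$. This is the union of the inner cubes of generation $j$.

Fix $m$. For $a\in F_j$ put
$$p_j(a)=\W_{y(a)}(4^{-m}s_j^2)-\W_{y(a)}(64s_j^2).$$
The sum over $j$ telescopes:
$$\sum_{j<J(a)}p_j(a)\le(m+3)\Big(\W_{y(a)}(4^{-m}s_{J(a)-1}^2)-\W_{y(a)}(64)\Big).$$
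The right side tends to zero uniformly in $a$. Indeed, both entropies tend to $W$, by the rescaling argument of Step 2.

Let $Q$ be an inner cube of generation $j$, with centre $a_Q$. Consider the balls of radius $\beta s_j$ about $a_Q$ and about the points $a_Q+\frac14s_je_b$. In each of these $k+1$ balls choose a point $a$ at which $p_j(a)\le C|Q|^{-1}\int_Qp_j$. The corresponding points $y(a)$ can serve as $x_0,\dots,x_k$ in part (iii). Their total pinching $G(Q)$ satisfies
\begin{equation}\label{carleson}
\sum_{Q\text{ inner}}|Q|\,G(Q)\le C\int_{Q_0}\sum_{j<J(a)}p_j(a)\,da\to0 .
\end{equation}

Define $\Gamma_j(z)=C_mG(Q)$ if $z\in\Omega$ and $u(z)$ lies in an inner cube $Q$ of generation $j$. Define $\Gamma_j(z)=2k$ for all other $z$. Then the rescaled form of (\ref{hole}) holds for {\it every} $z\in M_i$, with last term $\Gamma_j(z)$. In the second case this is because the left side is at most $2k$.

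Integrate this inequality in $z$ against $\nu_{a,j}=\nu_{y(a)}(4^{-m-1}s_j^2)$ and use the semigroup property. With
$$\epsilon_l(a)=\int_{s_l^2}^{4s_l^2}\!\int|\nabla^2u|^2d\nu_{y(a)}\,d\tau$$
we obtain
$$\epsilon_{j+1}(a)+\dots+\epsilon_{j+m}(a)\le C_*\epsilon_j(a)+\int\Gamma_j\,d\nu_{a,j}.$$
Sum over $0\le j<J(a)$. Each $\epsilon_l$ with $m\le l\le J(a)$ occurs $m$ times on the left, while $\sum_j\epsilon_j\le2k$. By (\ref{top}), the terms with $l<m$ contribute $o(1)$ to $\E$. Hence
\begin{equation}\label{sum}
m\int_{Q_0}\E(y(a),s_{J(a)})\,da\le2kC_*+\sum_j\int_{F_j}\!\int\Gamma_j\,d\nu_{a,j}\,da+o(1).
\end{equation}

To estimate the last sum, note that Lemma 2.1 (a), (b), (d) give
$$\nu_{a,j}\{z:|u(z)-a|\ge Ls_j\}\le Ce^{-L},\qquad\nu_{a,j}(M_i\setminus\Omega)\le Cs_j,$$
for $a\in F_j$ and all $L\ge0$. Here $C$ does not depend on $m$. Thus $\int_{F_j}\nu_{a,j}\{u\in Q\}\,da\le C|Q|$ for each cube $Q$ of generation $j$. So the first case in the definition of $\Gamma_j$ contributes $o(1)$, by (\ref{carleson}). The second case contributes at most
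$$C\sum_js_j+C\sum_j\int_{F_j}\exp\Big(-\frac{\operatorname{dist}(a,\R^k\setminus F_j)}{s_j}\Big)da .$$
The complement of $F_j$ consists of the exterior of $Q_0$ and the leaves of side at least $s_j$. The exterior contributes at most $Cs_j$ to the $j$-th integral. A leaf $Q$ of side $s\ge s_j$ contributes at most $Cs_js^{k-1}$, hence at most $C|Q|$ after summation over $j$. So the total is at most $C$.

Therefore (\ref{sum}) gives
$$\int_{Q_0}\E(y(a),s_{J(a)})\,da\le\frac Cm+o(1).$$
The integrand exceeds $\eta/4$ on the degenerate leaves. Neither the tree nor $C$ depends on $m$, and $m$ is arbitrary. This completes Step 3.

\head{Step 4. Conclusion.} For a leaf $Q$ put $\kappa(Q)=\diam_0E(Q)/\Lambda_i$. If $Q$ is light and has side $s$, then $\kappa(Q)\le\theta s$. For every leaf, $\kappa(Q)\le Cs$ by (\ref{ind}), Lemma 2.1 (c) and (C2).

Define $\tilde\phi_i$ on $Q_0$ by $\tilde\phi_i=\phi_i(y_Q)$ on each leaf $Q$. If a leaf $Q'$ touches $Q$ and is not larger than $Q$, then $y_{Q'}\in E(Q)$. So the jump of $\tilde\phi_i$ between them is at most $\kappa(Q)$. By Step 3, the total variation of $\tilde\phi_i$ is at most
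$$2k\sum_{Q\text{ leaf}}\kappa(Q)\,|Q|^{\frac{k-1}k}\le C\theta+o(1).$$
By the Poincar\'e inequality on $Q_0$, the function $\tilde\phi_i$ is within $C\theta+o(1)$ of a constant in $L^1(Q_0)$.

We also have $|\tilde\phi_i-\phi|\le\kappa(Q)+o(1)$ on each leaf $Q$, uniformly. To see this, take any leaves $Q_i$ and points $a_i\in Q_i$, and let $a=\lim a_i$. If the sides of the $Q_i$ tend to zero, then $u(y_{Q_i})\to a$, and so $\phi_i(y_{Q_i})\to\phi(a)$. Otherwise take $x\in X$ with $u(x)=a$. Then $x_i\in E(Q_i)$, and the inequality follows from $\phi_i(x_i)\to\phi(a)$.

Hence $\|\tilde\phi_i-\phi\|_{L^1(Q_0)}\le\theta+o(1)$. So $\phi$ is within $C\theta$ of a constant in $L^1(Q_0)$. Since $\theta$ is arbitrary, $\phi$ is constant on $Q_0$. This contradicts the choice of $Q_0$.

Thus $-Y$ is good. The estimate (\ref{expand}) follows, and Theorem A-1 is proved. \qed

\section{Convergence}

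\head{Proof of Theorem A-2} The diameter bound follows from (\ref{expand}) with $s=T/2$. By (\ref{shrink}), $\limsup_{s\to T}d_s\le\liminf_{t\to T}d_t$. So the pointwise limit $d_T$ exists and is finite. Letting $t\to T$ in Theorem A-1, we get
\begin{equation}\label{limit}
d_s-C\sqrt{T-s}\le d_T\le C\big(d_s+\sqrt{T-s}\big),\qquad T/2\le s<T.
\end{equation}

Given $\epsilon>0$, fix $s$ with $C\sqrt{T-s}\le\epsilon$. Then $d_t\le Cd_s+\epsilon$ for all $t\in[s,T]$. Hence the functions $d_t$, $0\le t\le T$, are equicontinuous on $M\times M$, and the convergence is uniform.

It follows that $M_T$ is compact, and that the quotient map is an $o(1)$-Gromov--Hausdorff approximation from $(M,d_t)$ to $M_T$. Midpoints for $d_t$ subconverge to midpoints for $d_T$, so $M_T$ is geodesic. \qed

\head{Proof of Theorem A-3} The inclusions (\ref{balls}) are (\ref{limit}) with $s=T-r^2$. By Lemma 2.1 (d), a $g(s)$-ball of radius $Cr$ has volume at most $C'r^n$. The second inclusion therefore gives the lower bound in (\ref{cover}).

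For the upper bound, Lemma 2.1 (d) shows that $M$ is covered by at most $Cr^{-n}\mathrm{Vol}(M,g(s))$ balls $B_s(x,r)$. Put $\rho=r/C$, with $C\ge1$ as in (\ref{balls}). By (\ref{limit}), each of these balls lies in a $g(T-\rho^2)$-ball of radius $C'\rho$. By Lemma 2.1 (d), the latter is covered by a bounded number of $g(T-\rho^2)$-balls of radius $\rho$. By (\ref{balls}), each of these lies in a $d_T$-ball of radius $r$. \qed

\end{document}
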